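\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title[Small Fatou and Julia components]{A short proof that most Fatou and Julia components of polynomials are small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zeng proved that the diameters of the Fatou components of a polynomial without irrationally neutral cycles tend to zero, as do those of the Julia components of any polynomial. We give a proof that uses neither the enhanced nest nor the Covering Lemma, nor any theorem that rests on them. They are replaced by an extremal choice of puzzle pieces and three elementary inequalities for hyperbolic area.
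\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C\to\C$ be a polynomial of degree $d\ge2$. This paper gives new proofs of two theorems of Zeng \cite{Z1} on the size of its Julia and Fatou components.

\begin{thm}\label{th:Julia}
For every $\epsilon>0$, only finitely many components of the Julia set of $f$ have diameter exceeding $\epsilon$.
\end{thm}

The main one is the following, in which the Julia set need not be connected or locally connected.

\begin{thm}\label{th:Fatou}
Suppose that no cycle of $f$ is irrationally neutral. Then, for every $\epsilon>0$, only finitely many Fatou components of $f$ have diameter exceeding $\epsilon$.
\end{thm}

Zeng conjectures that the assumption on cycles can be dropped. We do not address this.

The proof in \cite{Z1} quotes three deep results: the solution of the Branner--Hubbard conjecture \cite{KS,QY}, the theorem of Roesch and Yin on boundaries of Fatou components \cite{RY}, and the complex bounds for persistently recurrent critical points. All three depend on the enhanced nest of Kozlovski, Shen and van Strien \cite{KSS} and on the Covering Lemma of Kahn and Lyubich \cite{KL1}. Drach \cite{Dr} has recently found a short proof of the Covering Lemma. The nest is still present in the latest work on wandering ends, either directly \cite{Z2} or through \cite{QY}, as in the paper of Gao and Peng \cite{GP}.

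We use none of these results. Section \ref{sec:wandering} proves from scratch that wandering ends are trivial, by one argument that covers every type of recurrence. It contains the Branner--Hubbard conjecture as a special case. No thickening of puzzle pieces is needed either. Besides textbook material \cite{M} and the Straightening Theorem \cite{DH}, we quote one fixed point theorem for plane continua \cite{BFMOT}, stated as Theorem \ref{th:fixed}. It does the job done in \cite{Z1} by a Lefschetz count and by Kiwi's theorem on fibers \cite{Ki}. Gao and Peng \cite{GP} apply it to Zeng's puzzle for the same purpose.

Several ideas come from earlier work. Puzzles are due to Branner and Hubbard \cite{BH} and to Yoccoz, and ours are close to those of \cite{RY,Z1}. The division into wandering and periodic ends, and the pullback from the first exit in the periodic case, follow \cite{Z1}. Playing a small local degree against a large global one is the strategy of Kahn and Lyubich \cite{KL2}, and our extremal pieces are relatives of the last successors of \cite{KSS}. The use of hyperbolic area is inspired by Ye \cite{Ye} and Drach \cite{Dr}. The steps we have not seen elsewhere are the Gr\"otzsch-type inequality for areas, Lemma \ref{lem:area}(2), and the argument of Subsections \ref{sub:deep} and \ref{sub:trivial}.

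\vskip 0.3cm
\emph{Sketch of the proof of Theorem \ref{th:Fatou}.} Suppose that the boundaries of distinct Fatou components converge to a non-trivial continuum $K$. It lies in an end of a puzzle.

Assume that this end is wandering. Let $T_k$ be the deepest piece around $K$ that is mapped to depth zero with degree at most $A^k$, where $A$ depends only on $d$. Maximality rules out quick returns. Hence the iterate that takes $T_k$ up by $L$ levels has degree at most $A$ on $T_{k+1}$, however large $L$ is. Pulling back multiplies hyperbolic area by this small degree only, up to an additive constant, while crossing $L$ levels divides it by $\sqrt L$. So the area of $T_{k+1}$ in $T_k$ stays bounded, and a length--area estimate shows that $K$ is a point.

If the end is periodic, one refinement of the puzzle separates it from all bounded Fatou components. The components near it are then conformal pullbacks of sets of bounded hyperbolic diameter, so they shrink.

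\section{Puzzles and ends}

This section builds the puzzles and describes them near periodic points. We write $J_f$, $K_f$ and $G$ for the Julia set, the filled Julia set and the Green function. A \emph{disk} is a bounded simply connected domain, and $D(z,r)$ is a round one. A continuum is \emph{trivial} if it is a point, and \emph{full} if its complement is connected. Since $f$ has finite fibers, a continuum is trivial if and only if its image is.

If $C$ is a connected subset of a bounded open set $V$, then $\diam_VC$ is its diameter in the hyperbolic metric, of curvature $-1$, of the component of $V$ containing it. This quantity is bounded as long as $C$ stays in a fixed compact subset of $V$.

\subsection{Puzzles}

\begin{defi}
A \emph{puzzle} is a closed set $\Gamma\subset\C$ with $f(\Gamma)\subset\Gamma$ whose complement is a union of finitely many disjoint disks. Put $\Gamma_n=f^{-n}(\Gamma)$. The \emph{pieces of depth $n$} are the components of $\C\sm\Gamma_n$.
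\end{defi}

Pieces are disks, and two pieces are nested or disjoint. The map $f$ sends a piece of depth $n+1$ properly onto a piece of depth $n$. The Riemann--Hurwitz formula gives:

\begin{itemize}
\item[(RH)] Let $P$ have depth at least $j$. If a piece $Q\subset f^j(P)$ contains all critical values of $f^j|_P$, then $P\cap f^{-j}(Q)$ is a single piece.
\end{itemize}

\subsection{Ends}

An \emph{end} is a nested sequence $\e=(P_n)_{n\ge0}$ of pieces, where $P_n$ has depth $n$. Its \emph{impression} is the continuum $\bigcap\ol{P_n}$. The map $f$ acts on ends by $f(\e)=(f(P_{n+1}))_{n\ge0}$, and it maps impressions onto impressions. An end is \emph{preperiodic} if its orbit is finite, and \emph{wandering} otherwise. If a continuum and all its forward images avoid $\Gamma$, the pieces containing it form \emph{its end}.

A puzzle is \emph{admissible} if $\Gamma\cap J_f$ is finite and every end whose impression meets $\Gamma$ is preperiodic. In that case each $\Gamma_n$ is an admissible puzzle too.

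Let $\X$ be either the family of components of $K_f$ or the family of bounded Fatou components. In both cases $f$ acts on $\X$ in a finite-to-one way. For $X\in\X$ the boundary $\partial X$ is a continuum in $J_f$, and $f(\partial X)=\partial f(X)$. A \emph{limit} of $\X$ is a Hausdorff limit of boundaries of pairwise distinct members of $\X$. Forward images of limits are limits. The Julia components are the boundaries of the components of $K_f$, so Theorems \ref{th:Julia} and \ref{th:Fatou} both say that every limit is trivial.

\begin{defi}\label{def:adapted}
An admissible puzzle $\Gamma$ is \emph{adapted} to $\X$ if
\begin{itemize}
\item[(a)] every limit of $\X$ that meets $\Gamma$ is trivial;
\item[(b)] $\diam_{\C\sm\Gamma}\partial X$ is bounded over all $X\in\X$ with $\partial X\cap\Gamma=\emptyset$.
\end{itemize}
\end{defi}

The first example is the Branner--Hubbard puzzle $\Gamma^0=\{G\ge1\}$. Its impressions are the components of $K_f$. As $K_f$ is a compact set disjoint from $\Gamma^0$, this puzzle is adapted to both families.

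\subsection{Puzzles for connected Julia sets}

For the rest of this section we assume:
\begin{itemize}
\item[(H)] $J_f$ is connected, no cycle is irrationally neutral, and every periodic Fatou component is fixed.
\end{itemize}
Call the bounded fixed Fatou components \emph{basins}. They are finite in number and attracting or parabolic, and by Sullivan's theorem every bounded Fatou component eventually maps onto one of them. Every periodic point in $J_f$ is the landing point of a finite non-empty set of external rays, all periodic \cite[\S18]{M}.

For each basin $U$ we choose a fixed point $\beta_U\in\partial U$ and a \emph{trap}. This is a forward invariant continuum $S_U\subset U\cup\{\beta_U\}$ that contains $\beta_U$ and whose interior absorbs every compact subset of $U$. If $U$ is parabolic, $S_U$ is a closed attracting petal.

If $U$ is attracting, take a small closed disk $B$ about the fixed point, round in the Koenigs or B\"ottcher coordinate. Let $\gamma_0$ be an arc that avoids the critical orbits and crosses $B\sm f(B)$ from $f(z_0)$ to a point $z_0\in\partial B$. Let $\gamma_{n+1}$ be the lift of $\gamma_n$ that starts where $\gamma_n$ ends. These arcs have bounded hyperbolic length in $U$ and cross the disjoint sets $f^{-n}(B)\sm f^{1-n}(B)$. So they form a simple curve, and their Euclidean diameters tend to zero. The curve can therefore accumulate only at fixed points, so it lands at one, $\beta_U$. The trap is the union of $B$ and the closure of this curve.

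For $q\ge1$, let $Z^q$ be the set of fixed points of $f^q$ in $J_f$, and put
$$\Gamma^q=\{G\ge1\}\cup\bigcup_U S_U\cup\bigcup_R\ol R,$$
where $R$ runs over the external rays landing on $Z^q$. This is a puzzle, and $\Gamma^q\cap J_f=Z^q$. The next two lemmas concern this puzzle.

\begin{lem}\label{lem:topology}
\textup{(1)} Every impression is a full continuum in $J_f$.

\textup{(2)} The intersection of a piece with a basin is connected or empty.
\end{lem}

\begin{proof}
(1) Each Fatou point is interior to some $\Gamma^q_n$, so impressions lie in $J_f$. A bounded complementary component of an impression would thus be a Fatou component. After iterating, some impression would contain the boundary of a basin $U$.

Take a path in $S_U\cap U$ landing at $\beta_U$. The map $f|_U$ has degree at least two and $f$ is injective near $\beta_U$, so some lift of this path in $U$ lands at a point $\beta'\ne\beta_U$. For large $n$, the set $\Gamma^q_n$ then contains a crosscut of $U$ from $\beta_U$ to $\beta'$, and an external ray landing at each of these points. Together they cut the plane into two domains. Each domain meets both $U$ and $\C\sm K_f$, hence meets $\partial U$. So no closed piece of depth $n$ contains $\partial U$.

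(2) Every point of $\Gamma^q_n\sm U$ is joined to $\infty$ within that set: follow a lift of a path in a trap, if necessary, and then an external ray. So the closed sets $\Gamma^q_n\cup\{\infty\}$ and $\widehat\C\sm U$ have connected intersection. Neither separates two points of $P\cap U$, where $P$ is a piece of depth $n$. By Janiszewski's theorem, their union does not separate them either.
\end{proof}

An end is \emph{attached} at $\beta$ if its impression contains $\beta$.

\begin{lem}\label{lem:attached}
Let $\beta\in Z^q$.

\textup{(1)} The ends attached at $\beta$ are periodic and finite in number, and every piece whose closure contains $\beta$ belongs to one of them. In particular, $\Gamma^q$ is admissible.

\textup{(2)} If $f^q$ fixes the rays landing at $\beta$, it fixes every end attached at $\beta$.

\textup{(3)} If $f^q$ fixes an end attached at $\beta$, or if $\beta$ lies on the boundary of a basin, then $f^q$ fixes the rays landing at $\beta$.
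\end{lem}

\begin{proof}
Near $\beta$, the set $\Gamma^q_n$ consists of finitely many branches meeting only at $\beta$. They are the rays landing at $\beta$ and the local pullbacks of the traps that end there. Their cyclic order does not depend on $n$. Each gap between consecutive branches lies in one piece of each depth, and so determines an end. These are all the ends attached at $\beta$. Near $\beta$ the map $f^q$ is an orientation preserving homeomorphism, so it permutes the branches and the gaps by a rotation. This gives (1) and (2).

In (3), let $W$ be the depth-$0$ piece of the end, or the basin. It lies in one of the sectors into which the rays at $\beta$ cut the plane. Points of $W$ arbitrarily close to $\beta$ are mapped into $W$ by $f^q$. So this sector is locally preserved, and the rays are fixed.
\end{proof}

\subsection{Triviality of some periodic ends}

We quote the following case of \cite[Theorem 7.5.2]{BFMOT}; it is stated in this form in \cite[Theorem 3.1]{GP}.

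\begin{thm}\label{th:fixed}
Let $g$ be a polynomial of degree at least two with connected Julia set, and let $E\subset J_g$ be a full continuum with $g(E)=E$. Suppose that every fixed point in $E$ is repelling or parabolic, and that all external rays landing at these points are fixed. Then $E$ is trivial.
\end{thm}

\begin{prop}\label{prop:fixed}
Let $\e=(P_n)$ be an end of $\Gamma^q$, with impression $E$.

\textup{(1)} If $f^q(\e)=\e$, then $E$ is trivial.

\textup{(2)} Suppose that $\e$ is periodic, and that $P_n\subset P_n'$ for all $n$, where $(P_n')$ is an end of $\Gamma^1$ fixed by $f^q$. If $E$ meets the closure of a bounded Fatou component, then $E$ is trivial.
\end{prop}

\begin{proof}
(1) Apply Theorem \ref{th:fixed} to $f^q$, using Lemmas \ref{lem:topology}(1) and \ref{lem:attached}(3).

(2) By (1), it is enough to show that $f^q(\e)=\e$. Iterating by a multiple of the period of $\e$, we see that $E$ meets $\ol U$ for some basin $U$.

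Suppose that every $P_n$ meets $U$. The set $P_n'\cap U$ is connected and avoids $\Gamma^q_n$, so it lies in $P_n$. The piece $f^q(P_{n+q})$ meets $P_n'\cap U$, hence equals $P_n$.

Otherwise some $P_n$ misses $U$, and then $E\cap\ol U\subset\partial P_n\subset\Gamma^q_n$. Iterating again, we find a point of $E\cap\partial U$ in $Z^q$. Parts (3) and (2) of Lemma \ref{lem:attached} show that $f^q(\e)=\e$.
\end{proof}

\subsection{Around periodic points}

\begin{prop}\label{prop:adapted}
Each $\Gamma^q$ is adapted to the family of bounded Fatou components.
\end{prop}

\begin{proof}
Let $\beta\in Z^q$, and choose $p$ so that $g=f^p$ fixes $\beta$ and the rays landing there. By Lemma \ref{lem:attached}(2) and Proposition \ref{prop:fixed}(1), the ends of $\Gamma^p$ attached at $\beta$ have impression $\{\beta\}$. So, given $r>0$, there is $n$ such that all closed depth-$n$ pieces of $\Gamma^p$ containing $\beta$ lie in $D(\beta,r)$. Let $\eta>0$ be smaller than the distance from $\beta$ to the other pieces of that depth. Only finitely many bounded Fatou components $\Omega$ meet $\Gamma^p_n$, and all the others satisfy
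\begin{equation}\label{eq:near}
\dist(\beta,\partial\Omega)<\eta\quad\Longrightarrow\quad\ol\Omega\subset D(\beta,r).
\end{equation}
As $r$ is arbitrary, this proves (a).

For (b), let $h$ be the local inverse of $g$ at $\beta$. There is a bounded open set $W$ with $h(W)\subset W$ that contains $J_f\cap\{0<|z-\beta|\le R\}$ for some $R>0$: take a linearizing disk or a union of repelling petals. We may assume that $\beta$ is the only point of $Z^q$ in $\ol{D(\beta,R)}$. Fix $r$ so small that $g$ maps $D(\beta,r)$ into $D(\beta,R)$, with $h\circ g=\mathrm{id}$ there. Decrease $\eta$ so that every $\Omega$ with $0<\dist(\beta,\partial\Omega)<\eta$ satisfies \eqref{eq:near} and is not a basin.

Take such an $\Omega$. It eventually maps onto a basin, so there is a first $t$ with $\dist(\beta,g^t(\partial\Omega))\ge\eta$. Then $g^t(\partial\Omega)$ lies in $J_f\cap\{\eta\le|z-\beta|\le R\}$, a fixed compact subset of $W\sm\Gamma^q$. The map $h^t$ sends $W\sm\Gamma^q$ into $\C\sm\Gamma^q$, and $g^t(\partial\Omega)$ onto $\partial\Omega$. By the Schwarz lemma, $\diam_{\C\sm\Gamma^q}\partial\Omega$ is bounded independently of $\Omega$.

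We do this for each $\beta\in Z^q$. The remaining boundaries that avoid $\Gamma^q$ stay a definite distance from $Z^q$, so they lie in a fixed compact subset of $\C\sm\Gamma^q$.
\end{proof}

\section{Wandering ends}\label{sec:wandering}

In this section $f$ is an arbitrary polynomial, and we prove the following.

\begin{prop}\label{prop:wandering}
Let $\Gamma$ be an admissible puzzle and $K\subset J_f$ a continuum. Suppose that the images $K_s=f^s(K)$, $s\ge0$, avoid $\Gamma$, and that $\diam_{\C\sm\Gamma}K_s$ is bounded. If the end of $K$ is wandering, then $K$ is trivial.
\end{prop}

For $\Gamma=\Gamma^0$, this says that wandering Julia components are points, which is the theorem of \cite{KS,QY}.

\subsection{Shrinking and area lemmas}

The first lemma is standard.

\begin{lem}\label{lem:shrink}
\textup{(1)} Let $C_i\subset W_i$ be continua in uniformly bounded domains. If $\diam_{W_i}C_i$ is bounded and $\dist(C_i,\C\sm W_i)\to0$, then $\diam C_i\to0$.

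\textup{(2)} Let $F:U\to V$ be a proper holomorphic map of degree at most $N$ between disks, and let $C\subset U$ be a continuum. Then $\diam_UC\le 2N(\diam_VF(C)+\log 2N)$.
\end{lem}

\begin{proof}
(1) Take $w_i\notin W_i$ with $\dist(w_i,C_i)\to0$. For a fixed $R$ we have $W_i\subset D(w_i,R)\sm\{w_i\}$, and the hyperbolic metric of a punctured disk is complete.

(2) We may assume that $U=V=\D$ and $0\in F(C)$. Let $r=\max_C|F|$. The map $F$ is a product of at most $N$ automorphisms of $\D$. At each point of $C$ one of them has modulus at most $r^{1/N}\le1-(1-r)/N$. So the connected set $C$ is covered by $N$ hyperbolic balls of radius $\log\frac{2N}{1-r}\le\diam_VF(C)+\log2N$.
\end{proof}

Write $\area_UY$ for the hyperbolic area of an open subset $Y$ of a disk $U$. Like $\diam_U$, it decreases when $U$ is enlarged. Part (1) below is a Gauss--Bonnet computation, akin to the area estimates in \cite{Ye,Dr}. Part (3) is a length--area estimate of a classical kind; compare \cite{BC}.

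\begin{lem}\label{lem:area}
Let $U,V$ be disks, $Y\subset U$ an open set and $C\subset U$ a continuum.

\textup{(1)} If $F:U\to V$ is proper holomorphic of degree $N$, and at most $m$-to-one on $Y$, then
$$\area_UY\le m\area_VF(Y)+2\pi N.$$

\textup{(2)} If $U\subset V$, then $(\area_VY)^2\le\frac12\area_UY\cdot\area_VU$.

\textup{(3)} If $U\subset V$ and $\area_VU<\infty$, then $(\diam_VC)^2\le\diam_UC\cdot\area_VU$.
\end{lem}

\begin{proof}
Let $\rho=2/(1-|z|^2)$, so that $\Delta\log\rho=\rho^2$, and write $F^*\rho=(\rho\circ F)|F'|$. Unmarked integrals are over $\D$, against Lebesgue measure. We may assume that $V=\D$.

(1) Take $U=\D$ as well, so that $F$ is a Blaschke product. Put $\lambda=F^*\rho\le\rho$ and $w=\log(\rho/\lambda)\ge0$. Near the unit circle, $(1-|F|^2)/(1-|z|^2)$ is smooth, and on the circle it equals $|F'|>0$. So $w$ is smooth near the circle and vanishes on it, and its outward derivative is at most zero. Also $\Delta w=\rho^2-\lambda^2-2\pi\sum\delta_c$, the sum being over the $N-1$ critical points. Green's formula gives $\int(\rho^2-\lambda^2)\le2\pi(N-1)$. Finally, $\int_Y\lambda^2\le m\area_VF(Y)$.

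(2) Let $\phi:\D\to U$ be conformal and put $\psi=\phi^*\rho/\rho$. We claim that
\begin{equation}\label{eq:holder}
\int\psi^4\rho^2\le\frac12\int\psi^2\rho^2=\frac12\area_VU.
\end{equation}
By Fatou's lemma it suffices to prove the inequality for $\phi(rz)$ with $r<1$. Then $\psi$ is smooth on $\ol\D$ and vanishes on the circle. From $\Delta\log\psi=(\psi^2-1)\rho^2$ we get
$$\Delta(\psi^2)=4|\nabla\psi|^2-2(\psi^2-\psi^4)\rho^2.$$
The left side has integral zero, because $\nabla(\psi^2)=0$ on the circle. On the other hand, $\int\psi^2\rho^2\le4\int|\nabla\psi|^2$. In the half-plane model this follows from Hardy's inequality $\int_0^\infty u^2y^{-2}\,dy\le4\int_0^\infty(u')^2\,dy$, where $u(0)=0$, applied on vertical lines. Therefore $\int\psi^2\rho^2\le2\int(\psi^2-\psi^4)\rho^2$, which is \eqref{eq:holder}. By the Cauchy--Schwarz inequality,
$$(\area_VY)^2=\Big(\int_{\phi^{-1}(Y)}\psi^2\rho^2\Big)^2\le\area_UY\cdot\int\psi^4\rho^2,$$
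and (2) follows.

(3) Take two points of $C$ at hyperbolic distance $\ell$ in $U$. They are the images of $0$ and $\ell$ under a conformal map $\phi$ from the strip $\{|\operatorname{Im}z|<\pi/2\}$ onto $U$. Put $\lambda=\phi^*\rho$. Since $\lambda^2$ is subharmonic,
$$\int_0^\ell\lambda(x)^2\,dx\le\frac1\pi\int_0^\ell\Big(\int_{D(x,1)}\lambda^2\Big)dx\le\frac2\pi\area_VU.$$
The distance between the two points in $V$ is at most $\int_0^\ell\lambda\,dx\le(\ell\area_VU)^{1/2}$.
\end{proof}

\subsection{First entries and exits}

For the rest of the section, suppose that $K$ is a counterexample to Proposition \ref{prop:wandering}. Let $P_n(s)$ be the piece of depth $n$ containing $K_s$. A piece is \emph{visited} if it contains some $K_s$, and \emph{recurrent} if it contains $K_s$ for infinitely many $s$. For a piece $P$ of depth $n$, let $\deg P$ be the degree of $f^n|_P$. Thus $\deg P=\deg(f^j|_P)\cdot\deg f^j(P)$ for $j\le n$. Put
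$$b=2^{d-1},\qquad A=b^{2d}.$$

Choose $n_0$ so large that a critical point lying in a recurrent piece of depth $n_0$ lies in a recurrent piece of every depth. Replace $K$ by a forward image, so that all visited pieces of depth $n_0$ are recurrent, and replace $\Gamma$ by $\Gamma_{n_0}$. By Lemma \ref{lem:shrink}(2) the hypotheses persist, and now:
\begin{itemize}
\item[(N)] A critical point that lies in a visited piece lies in a recurrent piece of every depth.
\end{itemize}

\begin{lem}\label{lem:entry}
\textup{(1)} Let $\mathcal S$ be a set of pieces of depth $n$, and let $r\ge1$ be minimal with $P_n(s+r)\in\mathcal S$. Then $f^r$ has degree at most $b$ on $P_{n+r}(s)$.

\textup{(2)} For each $M$, only finitely many visited pieces have degree at most $M$.
\end{lem}

\begin{proof}
(1) This is the usual first entry argument. Let $R=P_{n+r}(s)$. If $f^i(R)\subset f^j(R)$ with $0\le i<j<r$, then $K_{s+r-(j-i)}\subset f^r(R)$, against the minimality of $r$. So $R,\dots,f^{r-1}(R)$ are disjoint. Together they contain at most $d-1$ critical points, counted with multiplicity.

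(2) Otherwise, by (1), there are arbitrarily deep pieces $P_n(0)$ of degree at most $bM$. By Lemma \ref{lem:shrink}(2), $K$ has bounded hyperbolic diameter in them. Since $K\subset J_f$, we have $\dist(K,\Gamma_n)\to0$. So $K$ is trivial by Lemma \ref{lem:shrink}(1), a contradiction.
\end{proof}

A piece $P$ of depth $n\ge p$ is \emph{$p$-periodic} if $P\subset f^p(P)$. For $P=P_n(s)$, this means that $P_{n-p}(s)=P_{n-p}(s+p)$. The next lemma says that a periodic stretch of the orbit can be crossed with bounded degree.

\begin{lem}\label{lem:exit}
If $P_n(s)$ is $p$-periodic, there is $r\ge1$ with $r+2p>n$ such that $f^r$ has degree at most $b$ on $P_{r+2p}(s)$.
\end{lem}

\begin{proof}
Let $\V_l=\{P_l(t):t>s\}$. We first show that $\#\V_l>l$, by a variant of the Morse--Hedlund argument \cite{MH}. Call $l$ \emph{stable} if each piece of $\V_l$ contains only one piece of $\V_{l+1}$.

Suppose that $l$ is stable. Let $P\in\V_{l+1}$, and let $Q$ be the piece of $\V_{l+1}$ inside $f(P)\in\V_l$. Every piece of $\V_{l+2}$ inside $P$ maps onto $Q$. By (N), these pieces contain all critical points in $P$. By (RH), there is only one such piece. So $l+1$ is stable. By induction $\#\V_l$ is bounded, and the end of $K$ has a finite orbit, a contradiction. Hence no $l$ is stable, and $\#\V_l>l$.

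In particular, the sequence $(P_p(t))_{t>s}$ cannot have period $p$. So there is a least $r\ge1$ for which $P_{2p}(s+r)$ is not $p$-periodic. Lemma \ref{lem:entry}(1) gives the degree bound. If $r+2p\le n$, applying $f^r$ to $P_{n-p}(s)=P_{n-p}(s+p)$ would give $P_p(s+r)=P_p(s+r+p)$, contrary to the choice of $r$.
\end{proof}

\subsection{Deepest pieces of bounded degree}\label{sub:deep}

By Lemma \ref{lem:entry}(2), we can make the following definition.

\begin{defi}
For $k\ge1$ and $s\ge0$, let $T_k(s)$ be the deepest piece that contains $K_s$ and has degree at most $A^k$.
\end{defi}

Every piece around $K_s$ of degree at most $A^k$ contains $T_k(s)$. So $T_{k+1}(s)\subset T_k(s)$, and $T_k(s)$ has depth at least $k$.

\begin{lem}\label{lem:return}
Suppose that $P=T_k(s)$ has depth $n$ and contains a critical point. Then $P$ is recurrent, and any two visits to $P$ are more than $n/(2d)$ apart in time.
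\end{lem}

\begin{proof}
Recurrence follows from (N). Suppose that $K_t,K_{t+p}\subset P$ with $1\le p\le n/(2d)$. Then $P$ is $p$-periodic, so
$$P\subset f^p(P)\subset\dots\subset f^{(2d-2)p}(P)=:V.$$
All these pieces contain a critical point, whence $\deg P\ge2^{2d-2}\deg V=b^2\deg V$. The piece $V$ is recurrent and has depth at least $2p$.

Take $r$ from Lemma \ref{lem:exit}. Pull $V$ back along the first entry of $K_{s+r}$ into $V$. This gives a piece $V'\subset P_{2p}(s+r)$ with $\deg V'\le b\deg V$. Pull $V'$ back by $f^r$ to a piece around $K_s$. That piece has depth at least $r+2p>n$ and degree at most $b^2\deg V\le A^k$. This contradicts the definition of $T_k(s)$.
\end{proof}

\begin{lem}\label{lem:key}
Let $P=T_k(s)$ have depth $n$.

\textup{(1)} For $0\le j\le n$, the iterate $f^j$ maps $T_{k+1}(s)$ into $T_k(s+j)$, with degree at most $A$.

\textup{(2)} For $1\le i\le k$, there is $j\le n$ with $f^j(P)\supset T_i(s+j)$ and $\deg(f^j|_P)\le A^{k-i+1}$.
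\end{lem}

\begin{proof}
(1) We first find a piece $Q$ with
$$K_s\subset Q\subset P,\qquad\deg Q\le A^{k+1},\qquad\deg(f^n|_Q)\le A.$$
If $P$ contains a critical point, let $Q$ be the pullback of $P$ along the first $2d$ returns of $K_s$ to $P$. These returns take total time more than $n$ by Lemma \ref{lem:return}, and have total degree at most $b^{2d}=A$ by Lemma \ref{lem:entry}(1). If $P$ contains no critical point, then $f$ maps it conformally onto $T_k(s+1)$, which has depth $n-1$. We then pull back the piece found for $s+1$. This recursion stops, since depths are positive.

Now $T_{k+1}(s)\subset Q$, which gives the degree bound. Let $R$ be the pullback of $T_k(s+j)$ by $f^j$ that contains $K_s$. Either $R\supset Q$, or $R\subset Q$ and then $\deg R\le A\cdot A^k$. In both cases $R\supset T_{k+1}(s)$.

(2) Take the least $j$ with $\deg f^j(P)\le A^i$. Then $f^j(P)\supset T_i(s+j)$. If $j>0$, minimality gives $\deg f^j(P)>A^i/d\ge A^{i-1}$, and the degree bound follows.
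\end{proof}

\subsection{Triviality of wandering ends}\label{sub:trivial}

\begin{proof}[Proof of Proposition \ref{prop:wandering}]
For $i<k$, put
$$a_{i,k}=\sup_s\,\area_{T_i(s)}T_k(s),\qquad a_k=a_{k,k+1},\qquad\delta_k=\sup_s\,\diam_{T_k(s)}K_s.$$
Each $\delta_k$ is finite, by the hypothesis on $K$ and Lemma \ref{lem:shrink}(2).

\emph{Step 1: $a_k$ is finite for large $k$.} Suppose that there are visited pieces of every depth whose closures meet $\Gamma$. By K\"onig's lemma, some end consists of such pieces. Its impression meets $\Gamma$, so it is preperiodic. Hence, for some $p$, there are arbitrarily deep visited $p$-periodic pieces. Lemma \ref{lem:exit} then gives arbitrarily deep visited pieces of degree at most $bd^{2p}$, contradicting Lemma \ref{lem:entry}(2).

So, for some $k_0$, the finitely many visited pieces of depth $k_0$ are compactly contained in pieces of depth zero. Thus $\area_{P_0(t)}T_k(t)\le M$ for all $t$ and all $k\ge k_0$, with $M<\infty$. Lemma \ref{lem:key}(1) with $j=n$ and Lemma \ref{lem:area}(1) give $a_k\le AM+2\pi A^k$.

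\emph{Step 2: $a_k$ is bounded for $k\ge k_0$.} Let $L=4A^2$, which is a power of $2$, and let $k\ge k_0+L$. Given $s$, take $j$ from Lemma \ref{lem:key}(2) with $i=k-L$. Apply Lemma \ref{lem:area}(1) to $F=f^j$, $U=T_k(s)$ and $Y=T_{k+1}(s)$. Here $F(Y)\subset T_k(s+j)$ and $F(U)\supset T_{k-L}(s+j)$, so
$$a_k\le A\,a_{k-L,k}+2\pi A^{L+1}.$$
Lemma \ref{lem:area}(2) gives $a_{i,i+2l}^2\le\frac12a_{i,i+l}\,a_{i+l,i+2l}$. By repeated bisection,
$$a_{k-L,k}\le L^{-1/2}\max(a_{k-L},\dots,a_{k-1}).$$
Therefore
$$a_k\le\tfrac12\max(a_{k-L},\dots,a_{k-1})+2\pi A^{L+1},$$
and by induction $a_k\le a$ for all $k\ge k_0$, for some constant $a$.

\emph{Step 3: $\delta_k$ is bounded.} Apply Lemma \ref{lem:key}(2) to $T_{k+1}(s)$ with $i=k$. Together with Lemma \ref{lem:shrink}(2), it gives $\delta_{k+1}\le2A^2(\delta_k+\log2A^2)$. By Lemma \ref{lem:area}(3), for $k\ge k_0$,
$$\delta_k^2\le a_k\,\delta_{k+1}\le2aA^2(\delta_k+\log2A^2).$$
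Hence $\delta_k$ is bounded.

So $K$ has bounded hyperbolic diameter in the pieces $T_k(0)$, whose depths tend to infinity. By Lemma \ref{lem:shrink}(1), $K$ is trivial. This contradiction proves the proposition.
\end{proof}

\section{Proofs of Theorems \ref{th:Julia} and \ref{th:Fatou}}

Both theorems will follow from one statement.

\begin{prop}\label{prop:limit}
Let $\Gamma$ be adapted to $\X$, and let $K=\lim\partial X_i$ be a non-trivial limit of $\X$. Then $K$ has an end, and this end is preperiodic. If it is periodic, its impression meets $\partial X_i$ for all large $i$.
\end{prop}

\begin{proof}
The forward images of $K$ are non-trivial limits. They avoid $\Gamma$ by Definition \ref{def:adapted}(a), and the bound in (b) passes to them. So $K$ has an end $\e=(P_n)$, which is preperiodic by Proposition \ref{prop:wandering}.

Suppose that $g=f^p$ fixes $\e$, and let $E$ be the impression. Choose $m$ so large that every critical point of $g$ in $P_{m+p}$ lies in all the $P_n$. Put $P=P_m$ and $P'=P_{m+p}$. By (RH), $P'\cap g^{-1}(P_n)=P_{n+p}$ for all $n\ge m$. Hence a point whose $g$-orbit stays in $P'$ belongs to $E$. Since $g$ is open, we also get $g(P'\sm E)\subset P\sm E$.

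Suppose that, along a subsequence, $C_i=\partial X_i$ avoids $E$. We may assume that $C_i\subset P'$. There is a first $t_i$ for which $C_i^*=g^{t_i}(C_i)$ is not contained in $P'$, and then $C_i^*\subset P\sm E$. We claim that, along a further subsequence, the $C_i^*$ lie in one disk $W\subset P\sm E$, with $\diam_WC_i^*$ bounded.

If infinitely many $C_i^*$ avoid $\Gamma_{m+p}$, then infinitely many lie in one piece $W\ne P'$ of depth $m+p$. The bound follows from (b) and Lemma \ref{lem:shrink}(2).

Otherwise we may assume that all $C_i^*$ contain the same point $z$ of the finite set $\Gamma_{m+p}\cap J_f$. We may also assume that the sets $g^{t_i}(X_i)$ are all equal or pairwise distinct. In the second case $C_i^*\to\{z\}$, by (a). So in both cases any disk $W\supset C_1^*$ gives the bound for large $i$. The bounded components of $\C\sm C_1^*$ lie in $P$ and in the Fatou set. They miss $E$, because $E$ is connected, avoids $C_1^*$ and meets $J_f$. Adding them to $C_1^*$ gives a full continuum in $P\sm E$, which has a disk neighborhood $W\subset P\sm E$. This proves the claim.

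The successive pullbacks of $W$ along the orbit from $C_i$ to $C_i^*$ lie in $P'\sm E$, where $g$ has no critical point. So $C_i$ has bounded hyperbolic diameter in a disk $W_i\subset P'\sm E$. As $C_i\to K\subset E$, Lemma \ref{lem:shrink}(1) shows that $K$ is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Julia}]
Let $\X$ be the family of components of $K_f$, and use the puzzle $\Gamma^0$. Suppose that there is a non-trivial limit. By Proposition \ref{prop:limit}, a forward image of it has a periodic end, whose impression meets infinitely many components of $K_f$. But this impression is a single component of $K_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Fatou}]
Let $\X$ be the family of bounded Fatou components, and suppose that $K=\lim\partial X_i$ is a non-trivial limit.

Assume first that $J_f$ is connected. Replacing $f$ by an iterate, we may assume (H). By Proposition \ref{prop:adapted}, we can apply Proposition \ref{prop:limit} to every $\Gamma^q$. After replacing $K$ by a forward image, its end for $\Gamma^1$ is fixed by some iterate $f^q$. After a second such replacement, its end for $\Gamma^q$ is periodic as well. The impression of this last end contains $K$ and meets $\partial X_i$ for large $i$. This contradicts Proposition \ref{prop:fixed}(2).

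In general, apply Proposition \ref{prop:limit} to $\Gamma^0$. We may assume that $K$ lies in a periodic component $E$ of $K_f$, and that $E$ contains all the $X_i$. In the notation of that proof, $P'\Subset P$, and $E$ is the non-escaping set of $g:P'\to P$. This map has degree at least two, since otherwise the Schwarz lemma would make $E$ a point. By the Straightening Theorem \cite{DH}, $g$ is topologically conjugate near $E$ to a polynomial $\tilde f$ whose filled Julia set is the image of $E$, and so is connected. Attracting, repelling and parabolic cycles keep their type under a topological conjugacy, so $\tilde f$ has no irrationally neutral cycle. The $X_i$ are components of the interior of $E$. They correspond to distinct Fatou components of $\tilde f$ with a non-trivial limit, contrary to the connected case.
\end{proof}

\end{document}
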